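\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Cbb}{{\mathbb{C}}}
\newcommand{\Pbb}{{\mathbb{P}}}
\newcommand{\Rbb}{{\mathbb{R}}}
\newcommand{\Zbb}{{\mathbb{Z}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cI}{{\mathcal{I}}}
\newcommand{\tC}{{\widetilde{C}}}
\newcommand{\cma}{{c_{\text{Ma}}}}

\title{Projective duality and a converse to the Pl\"ucker formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all but finitely many solutions of the Pl\"ucker equations in
nonnegative integers, of nonnegative expected dimension, are the characters of an
irreducible complex plane curve. Either the curve or its dual, whichever has the
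smaller degree, may be taken to have only nodes and cusps. This answers the
existence problem studied by Lefschetz in 1913, in the whole range predicted by a
count of constants and up to finitely many cases. In particular, in every large
degree $d$ there are curves with exactly $\kappa$ cusps and no other singularity
for each $\kappa\le d(d+3)/4$. We also show that the genus of a plane curve is not
bounded by any linear function of its degree and class.
\end{abstract}

\maketitle

%%%

\section{Introduction}\label{sec:intro}

The Chern-Mather class of an irreducible plane curve $C$ records its degree $d$
and its class $d^\vee=\deg C^\vee$. Duality interchanges these numbers, and Aluffi
\cite[\S3.1]{Alu} derives the Pl\"ucker formulas from the resulting involution on
Chern-Mather classes. Together with the geometric genus $g$, they determine the
numbers of cusps and nodes of $C$,
\begin{equation}\label{eqn:plu}
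\kappa=2d+2g-2-d^\vee,\qquad \delta=\frac{(d-1)(d-2)}2-g-\kappa,
\end{equation}
and symmetrically the numbers $\kappa^\vee$, $\delta^\vee$ of flexes and
bitangents. If $C$ has higher singularities, these are the usual Pl\"ucker
equivalents (the `virtual' cusps and nodes of \cite{Kul}), and they are still
nonnegative. This paper is concerned with the converse question: which solutions
of the Pl\"ucker equations come from curves?

Call a triple of integers $(d,d^\vee,g)$ {\em admissible\/} if $d,d^\vee\ge2$,
$g\ge0$, and $\kappa,\delta,\kappa^\vee,\delta^\vee$ are nonnegative. A node
imposes one condition on a curve and a cusp imposes two, so the curves with these
characters are expected to depend on
\begin{equation}\label{eqn:e}
e=\frac{d(d+3)}2-\delta-2\kappa=3d+g-1-\kappa=d+d^\vee-g+1
\end{equation}
parameters. The existence problem was studied by Lefschetz \cite{Lef} on the basis
of such a count. The count can fail: Zariski \cite{Zar} proved that there is no
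octic with $16$ cusps, although $(8,8,5)$ is admissible and has $e=12$. Our main
result is that it fails only finitely often.

\begin{theorem}\label{thm:main}
All but finitely many admissible triples with $g\le d+d^\vee+1$ are the degree,
class, and genus of an irreducible complex plane curve $C$. One may choose $C$
with only nodes and ordinary cusps if $d\le d^\vee$, and $C^\vee$ with only nodes
and ordinary cusps if $d^\vee<d$.
\end{theorem}

By duality it is enough to consider the case $d\le d^\vee$, that is,
$2\delta+3\kappa\le d(d-2)$. Here we prove a little more, allowing the expected
dimension to be negative.

\begin{theorem}\label{thm:nc}
There is an integer $d_0$ with the following property. If $d\ge d_0$ and
$\delta,\kappa\ge0$ are integers such that
\begin{gather*}
\delta+\kappa\le\frac{(d-1)(d-2)}2,\qquad 2\delta+3\kappa\le d(d-2),\\
\delta+2\kappa\le\frac{d(d+3)}2+\frac d{2000},
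\end{gather*}
then there is an irreducible plane curve of degree $d$ whose singularities are
exactly $\delta$ nodes and $\kappa$ ordinary cusps.
\end{theorem}

The most delicate case is that of curves with no nodes and about $d^2/4$ cusps.
For these we can also control the deformation theory. A curve is {\em regular\/}
(or $T$-smooth) if its equisingular family is smooth of dimension $e$ at that
curve; this requires $e\ge0$.

\begin{theorem}\label{thm:cusps}
There is a constant $c$ such that, for all large $d$, an irreducible curve of
degree $d$ with $\kappa$ ordinary cusps and no other singularity exists for every
$0\le\kappa\le d^2/4+d-c$. It may be chosen regular if $\kappa\le d(d+3)/4-c$.
\end{theorem}

We do not compute $d_0$ or list the exceptions, and we do not claim that $C$ and
$C^\vee$ can be made to have only nodes and cusps at the same time. The condition
$e\ge0$ is far from necessary. In \S\ref{ss:log} we show that $g$ can be of the
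order of $(d+d^\vee)\log(d+d^\vee)$.
\smallskip

The history of the problem is surveyed in \cite{GS} and \cite{GLS}. Severi settled
the case $\kappa=0$, and the duals of nodal curves cover a further classical range
(see \cite{Lef,Kul}). The closest earlier result is Shustin's theorem
\cite[Theorem~4.1]{Sh1}: regular curves exist if
$\delta+2\kappa\le(d^2-4d+6)/2$, that is, if $e\ge\frac72d-3$. Its consequences
for curves of given degree, class, and genus are drawn in \cite{KS}. This bound is
asymptotically optimal when $d^\vee$ is much larger than $d$. When the two are
comparable it leaves out a positive proportion of the range $e\ge0$, and all of it
when $d=d^\vee$. Curves with many more than $d^2/4$ cusps are known
\cite{Hir,CPS}; such examples do not by themselves give the intermediate values of
$(\delta,\kappa)$, since their singular points cannot be deformed independently.

Our proof uses Viro's patchworking \cite{Vir}, in the form developed by Shustin
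for singular curves \cite{Sh1,Sh2}. The treatment of long edges follows his
deformation patterns \cite{Sh3}, with Shabat polynomials in place of Chebyshev
polynomials. Patchworking constructions ordinarily leave about one free parameter
for each lattice point on the boundary of the Newton polygon, and this causes a
loss which is linear in $d$. The new ingredient is a periodic convex subdivision
of a strip (\S\ref{ss:strip}) that turns these parameters into cusps, so that only
a bounded number of them remain. To remove this last loss we work with curves that
are symmetric under a reflection. That coverings of the plane can produce more
cusps than expected is well known, cf.~\cite{Hir}; the double cover used here gains
$d/2$, and is available in every degree.

The three theorems are proven in \S\ref{sec:proofs}, and some complements are
collected in \S\ref{sec:examples}.

%%%

\section{Proofs}\label{sec:proofs}

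\subsection{Regular curves}\label{ss:reg}
Call a plane curve {\em ordinary\/} if it is reduced and has only nodes and
ordinary cusps. For an ordinary curve $C$ of degree $d$, possibly reducible, put
$e(C)=d(d+3)/2-\delta-2\kappa$. This number is additive in transversal unions. Let
$Z$ be the Tjurina scheme of $C$, of length $\delta+2\kappa$. Then $C$ is regular
if and only if the forms of degree $d$ surject onto $H^0(\cO_Z(d))$.

Fix the reflection $\sigma(x_0:x_1:z)=(x_0:x_1:-z)$, and call the line $z=0$ the
{\em mirror}. We say that $C$ is {\em $\sigma$-regular\/} if its equation is even
in $z$ and the even forms of degree $d$ surject onto $H^0(\cO_Z(d))^\sigma$.

On the normalization $\nu:\tC\to C$, let $H$ be the class of a line and $R$ the
reduced divisor over the cusps. Put $h=K_{\tC}+2H-R$ and $L=H+h$. If $C$ contains
no line, $h$ is the class of a line in the dual plane. Adjunction gives the exact
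sequence
\begin{equation}\label{eqn:seq}
0\to\cO_{\Pbb^2}\to\cI_Z(d)\to\nu_*L\to0 .
\end{equation}
We will use the following standard facts (cf.~\cite[\S2.2]{GLS}).

\smallskip
(R1) By \eqref{eqn:seq}, $C$ is regular if and only if $H^1(L)=0$, and a curve
with even equation is $\sigma$-regular if and only if $H^1(L)^\sigma=0$. The
restriction of $L$ to a component depends only on that component. Hence a
transversal union of regular curves is regular, and a transversal union
$A\cup B\cup\sigma B$ is $\sigma$-regular if $A$ is $\sigma$-regular and $B$ is
regular.

\smallskip
(R2) If $C$ is regular, the curves of degree $d$ induce a versal deformation of
all of its singular points at once. Each of these points can therefore be kept,
smoothed, or (for a cusp) turned into a node, independently of the others, and the
new curve is regular. Taking fixed loci under $\sigma$, we get the same statement
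for the $\sigma$-orbits of singular points of a $\sigma$-regular curve. This
includes nodes $z^2=x^2$ and cusps $z^2=x^3$ on the mirror.

\begin{lemma}\label{lem:fill}
Let $C$ be an irreducible ordinary curve of degree $d$ and genus $g_1$, with
$\kappa_1$ cusps. Let $g,\kappa\ge0$ satisfy $g+\kappa\le(d-1)(d-2)/2$. An
irreducible ordinary curve of degree $d$ and genus $g$, with $\kappa$ cusps, exists
in each of the following cases:
\begin{enumerate}
\item[(a)] $C$ is regular, $\kappa\le\kappa_1$, and $g\ge g_1$;
\item[(b)] $C$ is $\sigma$-regular with exactly two cusps on the mirror,
$\kappa\le\kappa_1-2$, and $g\ge g_1+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We need $\delta+\kappa$ singular points, and $C$ has $\delta+\kappa+g-g_1$ of them.
Thus (a) is immediate from (R2). For (b), keep $\lfloor\kappa/2\rfloor$ pairs of
cusps off the mirror. Keep the first cusp on the mirror if $\kappa$ is odd, and
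smooth it otherwise. The remaining orbits contain at least $\delta$ points. They
have size $1$ or $2$, and at least one has size $1$. So some of them add up to
exactly $\delta$ points; make these nodes, and smooth the rest.
\end{proof}

\begin{lemma}\label{lem:dual}
Let $C$ be an irreducible ordinary curve of degree $\ge2$ with $H^1(h)=0$. Then $C$
is regular, and the dual of a general equisingular deformation of $C$ is ordinary
and regular.
\end{lemma}

\begin{proof}
The vanishing of $H^1(h)$ is an open condition and implies $H^1(L)=0$. So $C$ is
regular, and we may assume that it is general in its family. Suppose that $C^\vee$
has a point $\lambda$ of multiplicity $\ge3$. Its scheme-theoretic preimage is a
divisor $D$ on $\tC$ of degree $\ge3$, and $\lambda$ and $D$ deform with $C$.

Let $p(u)$ and $\ell(u)$ be local parametrizations of $C$ and $C^\vee$, so that
$\langle\ell,p\rangle=\langle\ell',p\rangle=0$. A first order deformation
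corresponds to the section $s=\langle\ell,\dot p\rangle=-\langle\dot\ell,p\rangle$
of $L$. Differentiating the congruence $\ell\equiv\lambda \pmod D$ shows that
$\dot\ell-\dot\lambda$ is a multiple of $\ell'$ modulo $D$. Hence
$s|_D=-\langle\dot\lambda,p\rangle|_D$. Since $\langle\lambda,p\rangle$ vanishes on
$D$, the map $H^0(L)\to H^0(L|_D)$ has rank $\le2$. On the other hand, the same
vanishing shows that $H-D$ is effective. So $H^1(L-D)=0$ and the map is surjective,
a contradiction.

Therefore $C^\vee$ has only double points. A double point with one branch is dual
to a simple flex, so it is an ordinary cusp. Two branches of $C^\vee$ cannot be
tangent, since the corresponding branches of $C$ would be. Finally, $C$ and
$C^\vee$ have the same normalization and the same $L$.
\end{proof}

\subsection{Patchworking}\label{ss:patch}
Let $a,b$ be a basis of $\Zbb^2$. A {\em tile\/} is a lattice translate of one of
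the polygons with consecutive vertices
\begin{equation}\label{eqn:tiles}
0,\ a,\ 2a+2b,\ b\qquad\text{or}\qquad 0,\ a,\ 3a+3b,\ a+2b,\ b .
\end{equation}
A tile with $s$ vertices has primitive sides, no two of them parallel, and $s-3$
interior lattice points. For $a=(1,-1)$, $b=(0,1)$ the two tiles are the Newton
polygons of
\begin{equation}\label{eqn:models}
\begin{gathered}
y+(x^2-6x-3)+16xy^{-1},\\
(x+8)y+(x^3+12x^2+30x-8)-27xy^{-1}.
\end{gathered}
\end{equation}
The discriminants with respect to $y$ are $(x-1)^3(x-9)$ and $(x^2+8x+4)^3$. Thus
these polynomials are irreducible, and their singularities in $(\Cbb^*)^2$ are
$s-3$ ordinary cusps. (They are Horn--Kapranov curves, cf.~\cite{Kap}.) The
monomials $1,x,\dots,x^{s-2}$ span the sum of the Tjurina algebras, so the cusps
impose $2(s-3)$ independent conditions on the $2s-3$ coefficients. The
equisingular locus is then smooth of dimension $3$. Locally it consists of the {\em
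rescalings\/} $c_0f(c_1x,c_2y)$ of the given polynomial $f$.

A {\em plan\/} for a convex lattice polygon $\Delta$ is a subdivision into lattice
polygons, given by the domains of linearity of a convex function $\omega$ with
rational values at lattice points, in which some $2$-cells and some edges are {\em
marked}. We require the following.
\begin{enumerate}
\item[(P1)] The marked $2$-cells are tiles, and all other $2$-cells are triangles.
\item[(P2)] The marked edges are disjoint and have lattice length $\ge2$; those on
$\partial\Delta$ have length $3$. Every lattice point is a vertex or is interior to
a marked tile or marked edge.
\item[(P3)] For a function on the set of vertices, being affine on a marked tile
amounts to $s-3$ linear conditions. These conditions, taken over all marked tiles,
are independent.
\end{enumerate}
By (P2), a triangle of a plan has at most one side that is not primitive, and has
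lattice height $1$ over that side.

\begin{prop}\label{prop:patch}
Given a plan for $\Delta$, choose for each interior marked edge $E$, of length
$w_E$, integers $\delta_E,\kappa_E\ge0$ with $\delta_E+2\kappa_E=w_E-1$. Then there
is an irreducible Laurent polynomial $f$ with Newton polygon $\Delta$ such that:
\begin{enumerate}
\item[(a)] the singularities of $\{f=0\}$ in $(\Cbb^*)^2$ are $\sum\delta_E$ nodes
and $\sum\kappa_E+\sum(s-3)$ ordinary cusps, the last sum being over the marked
tiles;
\item[(b)] the truncations of $f$ to the sides of $\Delta$ have only simple roots
in $\Cbb^*$, except for one triple root for each marked boundary edge, and the
closure of the curve in the toric surface of $\Delta$ is smooth at the
corresponding points;
\item[(c)] the nodes, cusps, and triple roots impose independent conditions
(respectively $1$, $2$, and $2$ each) on the polynomials supported in $\Delta$.
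\end{enumerate}
\end{prop}

\begin{proof}
We look for $f$ in the form $\sum c_{ij}t^{\omega(i,j)}x^iy^j$, with $t$ small.
Replacing $t$ by a power, we may assume that all exponents of $t$ occurring below
are integers.

{\em Initial coefficients.} Consider the homomorphism of tori that sends a system
of nonzero vertex coefficients to its restrictions to the marked tiles, each taken
modulo rescaling. Its differential is surjective by (P3), so it is surjective. We
can therefore choose the $c_{ij}$, nonzero at all vertices, so that the truncation
of $\sum c_{ij}x^iy^j$ to each marked tile is a rescaling of \eqref{eqn:models} in
suitable monomial coordinates. On each marked edge we choose the interior
coefficients so that the truncation has a single root in $\Cbb^*$. We will let all
$c_{ij}$ vary near these values.

{\em Marked edges.} Let $E$ be an interior marked edge, of length $w$. After a
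monomial change of coordinates and the addition of an affine function to $\omega$,
we may assume that $E=[0,w]\times\{0\}$, that $\omega=0$ on $E$, and that $\omega$
has the same value $\gamma>0$ at the apexes $(k,1)$ and $(k',-1)$ of the adjacent
triangles. Then
\begin{equation}\label{eqn:edge}
f=G(x)+t^\gamma\big(\alpha x^ky+\beta x^{k'}y^{-1}\big)+\cdots,
\end{equation}
where $G$ collects all terms with $j=0$. An omitted term in $x^iy^j$ has order
$\ge\gamma|j|$ in $t$, and order $>\gamma$ if $|j|=1$. At $t=0$ and at the initial
coefficients, $G=c_{w0}(x-\xi_0)^w$. Let $\xi$ be the root of $G^{(w-1)}$ near
$\xi_0$, and let $q_0,\dots,q_{w-2}$ be the first Taylor coefficients of $G$ at
$\xi$. By the inverse function theorem, for small $t$ we may use the $q_i$ as
coordinates in place of the interior coefficients of $E$. We do this for all marked
edges simultaneously. Now substitute
\[
q_i=t^{\gamma(w-i)/w}p_i,\qquad x=\xi+t^{\gamma/w}X .
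\]
Then $t^{-\gamma}f$ is holomorphic at $t=0$, where it equals
\begin{equation}\label{eqn:pattern}
P(X)+\alpha\xi^ky+\beta\xi^{k'}y^{-1},\qquad P=c_{w0}X^w+\sum_{i\le w-2}p_iX^i .
\end{equation}

There is a plane tree with $w$ edges having $\delta_E$ vertices of degree $2$,
$\kappa_E$ vertices of degree $3$, and $\kappa_E+2$ leaves. Its Shabat polynomial
\cite[\S2.2]{LZ} has degree $w$, with $\delta_E$ simple and $\kappa_E$ double
critical points, and all of its critical values are $\pm1$. After multiplying it by
a constant and making an affine change of $X$, we obtain initial values of the
$p_i$ for which all critical values of $P$ are
$\pm2(\alpha\beta\xi^{k+k'})^{1/2}$. The singularities of \eqref{eqn:pattern} are
then $\delta_E$ nodes and $\kappa_E$ cusps. The sum of their Tjurina algebras is
$\Cbb[X]/(P')$, which has basis $1,X,\dots,X^{w-2}$. Hence the conditions for
keeping them can be solved for the $p_i$.

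For a marked boundary edge we define $q_0,q_1$ in the same way and impose
$q_0=q_1=0$. This produces a triple root.

{\em Gluing.} Rescale $x$, $y$, and $f$ by powers of $t$ so that $\omega$ vanishes
on a given marked tile. At $t=0$, $f$ becomes the truncation to that tile. Thus the
conditions for keeping all the chosen singular points and triple roots are
holomorphic equations in $t$ and in our parameters, satisfied at $t=0$ by the
initial values. We claim that at $t=0$ their differentials in the parameters are
independent. The equations of a marked edge can be solved for its own $p_i$ or
$q_i$, and at $t=0$ these occur in no other equation. An interior coefficient of a
tile occurs only in the equations of that tile. A linear relation among the
equations of the tiles would therefore give a relation among the conditions in
(P3), written in the logarithms of the vertex coefficients. This proves the claim.

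The implicit function theorem gives a solution for small $t$. For $t\ne0$ our
parameters are local coordinates on the space of polynomials, so (c) holds.

{\em No other singularities.} View $f$ as a polynomial over the field of Puiseux
series in $t$, with valuation $v$, and let $(x,y)$ be a singular point in the
torus. The terms of $f$ of least valuation at this point are supported on a cell of
the plan, and the truncation to this cell is singular at the leading coefficients
of $(x,y)$. This excludes vertices, primitive edges, and triangles. If the cell is
a tile, the point tends to one of its cusps. The deformation is equisingular there,
so the point is the cusp that we have constructed.

If the cell is an interior marked edge, then in \eqref{eqn:edge} we have
$x\to\xi_0$ and $|v(y)|<\gamma$. The equation $y\,\partial f/\partial y=0$ forces
the two displayed terms involving $y$ to have the same valuation, so $v(y)=0$. Then
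$f=0$ gives $v(G(x))\ge\gamma$, whence $v(x-\xi)\ge\gamma/w$. The point therefore
tends to a singular point of \eqref{eqn:pattern}, and is again one that we have
constructed. If the cell is a marked boundary edge, the apex of the adjacent
triangle gives the only term of least valuation in $y\,\partial f/\partial y$, which
is impossible. This proves (a). The same term shows that the curve is smooth at the
triple root. The other roots in (b) correspond to primitive edges, so they are
simple.

{\em Irreducibility.} Suppose $f=f_1f_2$ over the Puiseux field. The truncation to
each $2$-cell is irreducible, so exactly one of the corresponding initial forms of
$f_1,f_2$ is a monomial. Passing to a common edge shows that it is the same factor
for adjacent cells. This factor is then a monomial. Hence $f$ is irreducible for
general small $t$.
\end{proof}

\subsection{A rigid strip}\label{ss:strip}
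Let $\tau(i,j)=(i+2,j)$ and $\rho(i,j)=(-i,15-j)$. The following triangle and five
tiles, together with their images under the group generated by $\tau$ and $\rho$,
subdivide the strip $\Rbb\times[0,15]$. The vertices of the tiles are listed in the
order of \eqref{eqn:tiles}.
\[
\begin{array}{c|l|c}
\text{cell}&\text{vertices}&\text{gradient}\\ \hline
T&(1,0),\ (2,0),\ (1,1)&(16,0)\\
P_1&(0,0),\ (-1,1),\ (0,3),\ (1,1),\ (1,0)&(4,0)\\
P_2&(1,4),\ (2,3),\ (1,1),\ (0,3),\ (0,4)&(22,9)\\
P_3&(1,4),\ (0,6),\ (1,7),\ (2,4),\ (2,3)&(30,17)\\
K_1&(0,6),\ (1,4),\ (0,4),\ (-1,7)&(22,13)\\
K_2&(-1,7),\ (0,6),\ (1,7),\ (-1,8)&(28,19)
\end{array}
\]
All lattice points on the two boundary lines are vertices. Modulo $\tau$ there are
$32$ lattice points, of which $16$ are vertices, and $\sum(s-3)=16$. Thus the tiles
will carry one cusp for every two lattice points, {\em including\/} the points on
the boundary.

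\begin{lemma}\label{lem:strip}
This subdivision is given by the domains of linearity of a convex function. Any
finite set of its tiles satisfies \textup{(P3)}.
\end{lemma}

\begin{proof}
Assign gradients to the cells as in the table. Extend the assignment by letting
$\tau$ add $(20,8)$ and $\rho$ replace a gradient $\theta$ by $(60,46)-\theta$. Up
to symmetry there are thirteen interior edges, and the jumps of the gradient across
them are as follows.
\[
\begin{array}{ll@{\qquad}ll}
P_1\to T&(12,0)&K_1\to P_3&(8,4)\\
T\to\tau P_1&(8,8)&P_3\to\tau K_1&(12,4)\\
P_1\to P_2&(18,9)&K_1\to K_2&(6,6)\\
P_2\to\tau P_1&(2,-1)&P_3\to K_2&(-2,2)\\
P_2\to P_3&(8,8)&K_2\to\rho K_2&(4,8)\\
P_2\to K_1&(0,4)&K_2\to\tau^{-1}\rho K_2&(-16,0)\\
P_3\to\tau P_2&(12,0)&&
\end{array}
\]
Each jump is perpendicular to the edge and points into the second cell. So these
are the gradients of a continuous convex function with the required domains of
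linearity.

By periodicity, the conditions in (P3) are given by a $16\times16$ matrix $M(\tau)$
of Laurent polynomials. A relation among finitely many of them would force
$\det M(\tau)=0$. It therefore suffices to show that $M(-1)$ is invertible: a
function $u$ on the vertices which is affine on all tiles and satisfies
$u\circ\tau=-u$ must vanish.

Let $q=u(0,3)$, and let $m$ be the vertical slope of $u$ on $P_2$. Since
$u(2,3)=-q$, the tile $P_2$ gives
\[
u(0,4)=q+m,\qquad u(1,4)=m,\qquad u(1,1)=-2m .
\]
Next, $u(2,4)=-q-m$, and $P_3$ gives $u(0,6)=q+m$ and $u(1,7)=-2m$. Then $K_1$
gives $u(-1,7)=2q+m$. As $u(-1,7)=-u(1,7)$, we find $m=2q$. Finally $K_2$ gives
\[
u(1,7)=-4q,\qquad u(-1,8)=q .
\]
The same computation applies to $u\circ\rho$, with some $q'$ in place of $q$. Since
$\rho$ interchanges $(1,7)$ and $(-1,8)$, we get $q=-4q'$ and $q'=-4q$. Thus
$q=q'=0$. It follows that $u$ vanishes on $P_2,P_3,K_1,K_2$. It vanishes at three
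vertices of $P_1$, hence on $P_1$, and likewise on the other half of the strip.
\end{proof}

\subsection{Curves with boundedly many parameters}\label{ss:plans}
Let $\Delta_d$ be the convex hull of the lattice points with $i,j\ge0$ and
$i+2j\le d$. These points correspond to the even monomials of degree $d$, and there
are $d^2/4+d+O(1)$ of them. Let $\Sigma_d$ be the triangle $i,j\ge0$, $i+j\le d$.

\begin{lemma}\label{lem:plan}
For large $d$, each of $\Delta=\Delta_d$ and $\Delta=\Sigma_d$ has a plan with at
most two interior marked edges of even length, and with
\begin{equation}\label{eqn:count}
2\sum_{\textup{marked tiles}}(s-3)+\sum_{\textup{interior marked }E}(w_E-1)
=\#(\Delta\cap\Zbb^2)-O(1).
\end{equation}
For $\Delta_d$ there are exactly two marked boundary edges, both on the side $j=0$,
and $\sum(s-3)\le20d$. For $\Sigma_d$ there are none, and $\sum(s-3)\le40d$.
\end{lemma}

\begin{proof}
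We begin with $\Delta_d$. Let $a=0$ if $d$ is odd and $a=17$ if $d$ is even, and
put $J=(d-a-31)/2$. Cut $\Delta_d$ along the lines $j=15$, $j=16$, and $j=J$. Cut
the part $j\le15$ along $i=8$. Cut the part $16\le j\le J$ along $i=a+15$ and
$i+2j=d-15$, and also along $i=15,16,17$ if $d$ is even. Adding convex functions
with these creases, in two stages, gives a convex lattice subdivision. Its cells
include three or four disjoint {\em bands\/} of lattice width $15$:
\begin{itemize}
\item the bottom band, where $0\le j\le15$ and $i\ge8$;
\item the left band $a\le i\le a+15$ and the right band $d-15\le i+2j\le d$, where
$16\le j\le J$;
\item if $d$ is even, the band $0\le i\le15$, $16\le j\le J$.
\end{itemize}
Between the left and right bands lies a cell $W$. Its row at height $j$ has the odd
length $d-a-30-2j$.

Identify each band with a piece of the strip of \S\ref{ss:strip}. For the right
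band, transport the identification from the left band by the lattice reflection
$(i,j)\mapsto(d+a-i-2j,\,j)$. Give the vertices of the periodic subdivision lying
in a band their heights under the function of Lemma~\ref{lem:strip}. Give the
points $(i,0)$, $i=0,3,4,7,8$, strictly convex heights, and give the remaining
vertices of the coarse subdivision arbitrary heights. Refine the coarse subdivision
by these heights; such a refinement is again convex \cite[\S2.3]{DRS}.

Every periodic cell contained in a band is now a cell. On the left and right sides
of $W$ the heights are given by one and the same strictly convex function of $j$.
So $W$ is divided into trapezoids of height $1$, and its rows are edges. We mark:
\begin{itemize}
\item the rows of $W$ of length $\ge3$;
\item the edge $i=16$, $16\le j\le J$, if $d$ is even;
\item the edges $[0,3]\times\{0\}$ and $[4,7]\times\{0\}$;
\item the tiles of each band, except those within a fixed distance of its ends.
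\end{itemize}
The distance is chosen so that the convex hull of the marked tiles of a band is
covered by periodic cells contained in the band. All but $O(1)$ lattice points lie
in a band or in the interior of a marked edge, and this gives \eqref{eqn:count}.
The bands have at most $16(d+3d/2)$ lattice points, so $\sum(s-3)\le20d$. Property
(P3) follows from Lemma~\ref{lem:strip}, since the bands are disjoint.

We obtain (P1) and (P2) by two further refinements, which preserve all marked
cells. First, pull in turn each lattice point that lies on no marked tile or edge,
that is, lower its height slightly \cite[\S4.3]{DRS}. Such a point becomes a vertex,
and all $2$-cells containing it become triangles. This gives (P2).

Second, divide the vertices into classes: the vertices of the marked tiles of each
band form one class, and every other vertex is a class by itself. Add a small
general affine function to the heights in each class. An affine function can take
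arbitrary values at three vertices of a cell. So a cell that is still not a
triangle has all of its vertices in one class. If it is unmarked, it is then
spanned by at least four vertices of an unmarked periodic tile. Four vertices of a
tile do not form a parallelogram, so their convex hull contains a further lattice
point, necessarily interior to that tile. This point has been pulled, a
contradiction. Thus (P1) holds.

For $\Sigma_d$, note that $(i,j)\mapsto(i,d-i-j)$ carries the lattice points with
$i+2j>d$ onto those of $\Delta_{d-1}$. The heights $\max(0,i+2j-d-\frac12)$ define a
convex subdivision having $\Delta_d$ and a copy of $\Delta_{d-1}$ as disjoint
cells. Carry out the construction in both, without marking boundary edges, and then
apply the last two refinements to all of $\Sigma_d$.
\end{proof}

\begin{prop}\label{prop:curves}
There is a constant $c$ such that the following hold for large $d$.
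\begin{enumerate}
\item[(a)] For every even $\kappa$ with $41d\le\kappa\le d^2/4+d-c$ there is an
irreducible $\sigma$-regular curve $A$ of degree $d$ with $\kappa$ cusps, exactly
two of them on the mirror, and with $e(A)\le-d/2+c$.
\item[(b)] For every $0\le\kappa\le d(d+3)/4-c$ there is an irreducible regular
curve of degree $d$ with $\kappa$ cusps and no nodes.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Apply Proposition~\ref{prop:patch} to the plan for $\Delta_d$. By
\eqref{eqn:count}, the numbers $\delta_0,\kappa_0$ of nodes and cusps of $f$ in the
torus satisfy $\delta_0+2\kappa_0=d^2/4+d-O(1)$. Varying the $\kappa_E$, we can give
$\kappa_0$ any value between $20d$ and $d^2/8+d/2-O(1)$.

Let $A$ be the closure of $\{f(x,z^2)=0\}$. Each singular point of $f$ in the torus
gives two singular points of $A$, of the same type. Each of the two triple roots of
$f(x,0)$ gives a cusp on the mirror. By Proposition~\ref{prop:patch}(b), $A$ is
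smooth at all of its other points on the coordinate lines. (For odd $d$ these
include $(0:0:1)$, where $A$ is transversal to $x_0=0$.) The double cover
$A\to\{f=0\}$ is branched at the simple roots of $f(x,0)$, so $A$ is irreducible.
The invariant part of the Tjurina algebra of a cusp $z^2=x^3$ has basis $1,x$, so
Proposition~\ref{prop:patch}(c) says precisely that $A$ is $\sigma$-regular.
Finally, $A$ has $2\kappa_0+2$ cusps and
\[
e(A)=\frac{d(d+3)}2-2(\delta_0+2\kappa_0)-4=-\frac d2+O(1).
\]

(b) Use the plan for $\Sigma_d$, with each $\kappa_E$ maximal. This gives an
irreducible regular curve with at most two nodes and $d(d+3)/4-O(1)$ cusps. Now
apply (R2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cusps}]
The second assertion is Proposition~\ref{prop:curves}(b). For the first, take the
largest $\kappa$ allowed in Proposition~\ref{prop:curves}(a). By (R2) we can smooth
all nodes and any number of cusps, using a cusp on the mirror to adjust the parity.
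\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:nc}}\label{ss:mainpf}
The curves $A$ have class much larger than their degree. To reach the remaining
characters we combine them with copies of one fixed curve of the opposite kind.

\begin{lemma}\label{lem:B}
There is an irreducible regular ordinary curve $B$, of degree $m\ge10^4$, such that
$e(B)\le m/10^4$ and $g(B)\le0.26\,\kappa(B)$.
\end{lemma}

\begin{proof}
For large $n$, Proposition~\ref{prop:curves}(b) gives a regular curve of degree $n$
with $n^2/4+O(n)$ cusps and no nodes. Add a general line and smooth the $n$ new
nodes. We get an irreducible curve of degree $n+1$ whose Tjurina scheme, by
semicontinuity, imposes independent conditions on forms of degree $n$. Twisting
\eqref{eqn:seq} by $\cO(-1)$ shows that $H^1(h)=0$. By Lemma~\ref{lem:dual}, the
dual $B$ of a general equisingular deformation is ordinary and regular. It has
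degree $m=n^2/4+O(n)$, class $n+1$, and $e(B)=O(n)$. By \eqref{eqn:plu} and
\eqref{eqn:e}, $g(B)=m+O(n)$ and $\kappa(B)=4m+O(n)$. Take $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nc}]
Fix $B$ as in Lemma~\ref{lem:B}; the terms $O(1)$ below may depend on it. Let $d$
be large. In terms of $g=(d-1)(d-2)/2-\delta-\kappa$, the hypotheses read
\begin{equation}\label{eqn:hyp}
g\ge0,\qquad g\ge\frac{\kappa-d+2}2,\qquad g\ge\kappa-3d+1-\frac d{2000}.
\end{equation}
It suffices to construct a curve to which Lemma~\ref{lem:fill} applies. We
distinguish three cases.

\smallskip
{\em Case 1: $\kappa\ge41d$.} Since $\delta\ge0$, we have
$\kappa\le d(d+3)/4+d/4000$. So Proposition~\ref{prop:curves}(a) gives a curve $A$
with $\kappa+2$ or $\kappa+3$ cusps. By \eqref{eqn:e} its genus is at most
$\kappa-3d-d/2+O(1)$, and this is less than $g$. Apply Lemma~\ref{lem:fill}(b).

\smallskip
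{\em Case 2: $2.6d\le\kappa<41d$.} Choose $b=d/500+O(1)$ with $b\equiv d\pmod2$. Let
$k\ge0$ be the largest integer such that
\begin{equation}\label{eqn:k}
2km\le d-b\qquad\text{and}\qquad 2k\,\kappa(B)\le\kappa-41b,
\end{equation}
and define $l\ge0$ by $d=b+2km+2l$. Choose an even number $\kappa_A$ such that
$\kappa_1=\kappa_A+2k\,\kappa(B)$ equals $\kappa+2$ or $\kappa+3$. Then
$41b\le\kappa_A\le41d+3$. Since $d$ is large, Proposition~\ref{prop:curves}(a)
gives a curve $A$ of degree $b$ with $\kappa_A$ cusps.

Add to $A$ the curves $B'\cup\sigma B'$ for $k$ general projective translates $B'$
of $B$, and for $l$ general lines $B'$. By a dimension count, the new intersections
are all nodes and the new cusps lie off the mirror. To see that $B'$ and
$\sigma B'$ are not tangent, note that a tangency along a given contact element off
the mirror imposes four conditions on the translate of $B$, while contact elements
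depend on three parameters. On the mirror the element must be $\sigma$-invariant,
and these numbers are two and one.

By (R1) the union is $\sigma$-regular. For each $B'$, smooth one node of $A\cap B'$
and its image under $\sigma$. The result is an irreducible $\sigma$-regular curve of
degree $d$ with $\kappa_1$ cusps, exactly two of them on the mirror. Its genus and
expected dimension are
\[
g_1=g(A)+2k\,g(B),\qquad e_1=e(A)+2k(e(B)+1)+6l .
\]
By Lemma~\ref{lem:fill}(b), we only need to check that $g_1<g$.

If $l<m$, then
\[
e_1\le-\frac d{1000}+\frac{2d}{10^4}+O(1).
\]
Thus $g_1=e_1+\kappa_1-3d+1\le\kappa-3d-0.0008d+O(1)$. This is less than $g$ by the
third inequality in \eqref{eqn:hyp}.

If $l\ge m$, then $k+1$ violates the second inequality in \eqref{eqn:k}, so
$\kappa_A\le41b+O(1)=0.082d+O(1)$. Also $g(A)\le\kappa_A$, by \eqref{eqn:e}. Hence
$g_1\le0.082d+0.26\kappa+O(1)$, and the second inequality in \eqref{eqn:hyp} gives
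\[
g-g_1\ge0.24\kappa-0.582d-O(1)\ge0.042d-O(1)>0 .
\]

\smallskip
{\em Case 3: $\kappa<2.6d$.} Here the classical construction suffices. Let
$g_1=\min(g,\lfloor0.4d\rfloor)$ and $n=\lfloor d/2\rfloor+1-g_1$. Since
$n\ge d/10$, there is an irreducible nodal curve of degree $n$ and genus $g_1$:
smooth suitable nodes of $n$ general lines. For this curve $h$ has degree
$2n+2g_1-2=2\lfloor d/2\rfloor$, so $H^1(h)=0$. By Lemma~\ref{lem:dual} we may
assume that its dual is ordinary and regular. The dual has degree
$2\lfloor d/2\rfloor$, genus $g_1$, and
\[
\kappa_1=3\lfloor d/2\rfloor+3g_1-3
\]
cusps. If $d$ is odd, add a general line and smooth one of the new nodes. If
$g_1=g$, then $\kappa\le d+2g-2\le\kappa_1$ by \eqref{eqn:hyp}. Otherwise
$\kappa_1=2.7d-O(1)>\kappa$. In both cases Lemma~\ref{lem:fill}(a) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Admissibility and the condition $e\ge0$ are symmetric in $d$ and $d^\vee$. By
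biduality we may therefore assume $d\le d^\vee$. If $d\ge d_0$, the curve is given
by Theorem~\ref{thm:nc}. If $d<d_0$, the inequalities $\delta,\kappa\ge0$ bound $g$
and $d^\vee$, and only finitely many triples remain.
\end{proof}

%%%

\section{Examples and applications}\label{sec:examples}

\subsection{Self-dual characters}\label{ss:selfdual}
The Chern-Mather class of a plane curve is
$\cma(C)=d[\Pbb^1]+(2d-d^\vee)[\Pbb^0]$. It is fixed by the involution of
\cite{Alu} exactly when $d=d^\vee$, in which case all Pl\"ucker characters of $C$
and $C^\vee$ agree. Zariski's octic would be such a curve. In large degree there is
no similar obstruction.

\begin{corol}
For all large $d$ and every $0\le g\le2d+1$ there is an irreducible plane curve of
genus $g$ with $\cma(C)=d[\Pbb^1]+d[\Pbb^0]$, whose singularities are $d+2g-2$
ordinary cusps and $(d^2-5d+6)/2-3g$ nodes.
\end{corol}

\begin{proof}
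These numbers satisfy the hypotheses of Theorem~\ref{thm:nc}, with
$2\delta+3\kappa=d(d-2)$ and $e=2d+1-g$.
\end{proof}

The statement concerns only the characters. The curves need not be projectively
equivalent to their duals.

\subsection{Beyond the count of constants}\label{ss:log}
Theorem~\ref{thm:main} says that the inequality $g\le d+d^\vee+1$ is essentially
sufficient for existence. No inequality of this shape is necessary. Iterated Kummer
coverings were used in \cite{Hir} to produce many cusps; here we alternate them
with duality.

\begin{prop}\label{prop:log}
For every $k\ge0$ there is an irreducible plane curve with
\[
d+d^\vee=4^{k+1}\qquad\text{and}\qquad 2g-2\ge(3k-2)\,4^k .
\]
\end{prop}

\begin{proof}
For $k=0$ take a conic. Given a curve $C$ for $k$, dualize it if necessary so that
$d\ge d^\vee$, and place it in general position with respect to the coordinate
triangle. Let $C'$ be its preimage under
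$(x_0:x_1:x_2)\mapsto(x_0^2:x_1^2:x_2^2)$, a curve of degree $2d$. On
normalizations, $C'\to C$ is a $(\Zbb/2)^2$-cover branched at $3d$ points. The
inertia groups generate, so $C'$ is irreducible, and
\[
2g'-2=4(2g-2)+6d,\qquad \kappa'=4\kappa .
\]
By \eqref{eqn:plu} the class of $C'$ is $4d^\vee+2d$, so the sum of degree and
class has been multiplied by $4$. Since $6d\ge3\cdot4^{k+1}$, we also have
$2g'-2\ge(3k+1)4^{k+1}$.
\end{proof}

We do not know whether $(d+d^\vee)\log(d+d^\vee)$ is the true order of magnitude of
the largest possible genus.

\end{document}
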